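\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\M}{\overline{\mathcal{M}}}
\newcommand{\X}{\overline{X}}
\newcommand{\Mod}{\mathrm{Mod}}

\begin{document}

\title{Weights on finite covers of $\cM_{g,n}$ via the Hodge bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using a characteristic class of the Hodge bundle that vanishes on the boundary of the moduli space of curves but is positive along spans of Schiffer variations, we prove that a logarithmic form of degree at most $g-2$ on a finite \'etale cover of $\cM_{g,n}$ has no poles. This bounds the weights in the cohomology of every finite-index subgroup of the mapping class group. In particular, the second cohomology is pure when $g\geq 4$.
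\end{abstract}

\maketitle

\section{Introduction}

A finite-index subgroup $\Gamma$ of the pure mapping class group $\Mod_{g,n}$ corresponds to a finite \'etale cover $X$ of $\cM_{g,n}$. The group $H^k(\Gamma;\Q)=H^k(X;\Q)$ therefore carries a mixed Hodge structure, with weights between $k$ and $2k$. It is \emph{pure} if only the weight $k$ occurs, which means that all of its classes extend to a smooth compactification of $X$.

For the full mapping class group, the cohomology in low degrees is independent of $g$ by Harer's theorem \cite{Harer}. Pikaart \cite{Pikaart} showed that it is pure in this range, and Madsen and Weiss \cite{MW} computed it. Putman \cite{PutmanStable} proved that abelian level structures do not change the stable cohomology. The same might hold for every subgroup of finite index, but already in degree one this is Ivanov's question \cite{Ivanov} on the vanishing of $H^1(\Gamma;\Q)$.

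A positive answer would imply that $H^k(\Gamma;\Q)$ is pure in a range of degrees that grows with $g$ and does not depend on $\Gamma$. For $k=1$ and $g\geq 3$, purity is a theorem of Bridson \cite{Bridson} and Putman \cite{PutmanNote}, who showed that powers of Dehn twists vanish in $H_1(\Gamma;\Q)$. Holomorphic $1$-forms on $\cM_g$ and on some of its covers have also been studied in \cite{FPT, FNPT}, by cutting down to curves and surfaces, and the problem of treating forms of higher degree is raised in \cite{FPT}. For $k\geq 2$, we know of no earlier improvement on the general bound $2k$ that applies to all $\Gamma$.

We prove purity for the outermost pieces of the Hodge decomposition, in every degree up to $g-2$.

\begin{theorem}
\label{main}
Let $g\geq 2$ and $n\geq 0$, let $\Gamma\subset\Mod_{g,n}$ be a subgroup of finite index, and let $X\to\cM_{g,n}$ be the corresponding cover. If $k\leq g-2$, then every $k$-form on $X$ with logarithmic poles at infinity has no poles at all. Equivalently,
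\[F^kH^k(\Gamma;\C)\subset W_kH^k(\Gamma;\C).\]
Moreover, multiplication by $\kappa_1^{g-2-k}$ is injective on $F^kH^k(\Gamma;\C)$.

In particular, the weights of $H^k(\Gamma;\Q)$ are at most $2k-2$ for $2\leq k\leq g-2$, and $H^2(\Gamma;\Q)$ is pure for $g\geq 4$.
\end{theorem}

No congruence hypothesis is placed on $\Gamma$. The range depends on neither $\Gamma$ nor $n$, and for large $g$ it extends past Harer's stable range. The statement about $\kappa_1$ is an instance of the hard Lefschetz property in dimension $g-2$, in the spirit of Faber's comparison \cite{Faber} of $\cM_g$ with a projective variety of that dimension.

The proof plays two facts against each other. On the one hand, the residue of a form along a boundary stratum is annihilated by the Chern classes of the normal bundle, which are sums of psi classes. On the other hand, a holomorphic form of small degree is never annihilated by a psi class. To prove the second fact, we integrate against Faber's class $\lambda_g\lambda_{g-1}$, which takes the place of a complete subvariety of dimension $g-2$ through a general point. Chern classes of normal bundles are also the source of purity in \cite{Pikaart}, and the pointwise study of Chern forms of the Hodge bundle was used by Keel and Sadun \cite{KS} to bound complete subvarieties of $\mathcal{A}_g$.

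\subsection{Future work}

Theorem \ref{main} falls short of full purity when $k\geq 3$. It leaves open the Hodge types $(p,q)$ with $p,q<k<p+q$, of which the first is the type $(2,2)$ in $H^3$; see Remark \ref{limits}. The bound $k\leq g-2$ is optimal for $g=2$, where the logarithmic derivative of a cross-ratio of Weierstrass points has poles. We do not know whether it is optimal in higher genus.

\subsection{Outline of the paper}

Section \ref{prelim} describes a compactification of $X$, the residues of logarithmic forms along its strata, and the properties of the Hodge bundle that we use. In Section \ref{proof}, we establish the positivity of $\lambda_g\lambda_{g-1}$ on holomorphic forms and deduce Theorem \ref{main}. We end by explaining the topological content of the top-weight case.

\section{Preliminaries on covers of $\cM_{g,n}$ and the Hodge bundle}
\label{prelim}

We work over $\C$. Cohomology has complex coefficients unless otherwise indicated.

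\subsection{The cover and its boundary}
\label{cover}

Restriction to a subgroup of finite index is an injective morphism of mixed Hodge structures, and so it is strict for both filtrations. We may therefore assume that $\Gamma$ is normal and torsion-free. Then $X$ is a smooth quasi-projective variety. If $\ell$ is the index of $\Gamma$, the $\ell$th power of every Dehn twist lies in $\Gamma$.

Let $\M_{g,n}(\ell)$ be the stack of stable twisted curves with stabilizers of order $\ell$ at all nodes \cite{Chiodo}. It is a smooth and proper Deligne--Mumford stack containing $\cM_{g,n}$ as the complement of a normal crossing divisor. If $t_1,t_2,\ldots$ are the smoothing parameters of the nodes, its map to $\M_{g,n}$ is given locally by $t_i=s_i^{\ell}$, with the other coordinates unchanged. A loop around $s_i=0$ is the $\ell$th power of a Dehn twist, so our cover extends to a finite \'etale cover
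\[\X\longrightarrow\M_{g,n}(\ell).\]
Thus $\X$ is a smooth and proper Deligne--Mumford stack with projective coarse space, and $D=\X\setminus X$ has normal crossings.

Let $G$ be a stable graph with edges numbered $1,\ldots,e$, and set
\[\M_G=\prod_u\M_{g(u),n(u)},\qquad \cM_G=\prod_u\cM_{g(u),n(u)},\]
where $u$ runs over the vertices. The formula for the genus of $G$ reads
\begin{equation}
\label{genus}
\sum_u\big(g(u)-1\big)=g-1-e.
\end{equation}
By a \emph{stratum of type $G$} we mean a connected component $B$ of the reduced fiber product of $\X$ and $\M_G$ over $\M_{g,n}$. Locally, $B$ is the subspace $s_1=\cdots=s_e=0$. It is therefore smooth and proper, and its normal bundle in $\X$ is a sum of line bundles $N_1\oplus\cdots\oplus N_e$ with
\begin{equation}
\label{normal}
\ell\, c_1(N_i)=-(\psi_i'+\psi_i'').
\end{equation}
Here $\psi_i'$ and $\psi_i''$ are the psi classes at the two halves of the $i$th edge.

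Let $B^{\circ}\subset B$ be the preimage of $\cM_G$. The map $B^{\circ}\to\cM_G$ is proper and \'etale, so $B^{\circ}$ is a finite gerbe over a finite \'etale cover $B'$ of $\cM_G$. The stacks $B^{\circ}$ and $B'$ have the same differential forms and the same cohomology. A finite-index subgroup of a product of groups contains a product of finite-index subgroups. Hence $B'$ has a finite \'etale cover of the form
\begin{equation}
\label{product}
Y=\prod_uY_u,
\end{equation}
where each $Y_u$ is a connected smooth variety, finite and \'etale over $\cM_{g(u),n(u)}$. In this way, forms and cohomology classes on $B^{\circ}$ pull back injectively to $Y$.

\subsection{Logarithmic forms and their residues}

A holomorphic form on a smooth variety is \emph{of the first kind} if it extends holomorphically to one, and hence every, smooth compactification. Such forms are closed and inject into cohomology \cite{Deligne}. On a product of varieties, they are spanned by products of forms of the first kind on the factors.

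Holomorphic forms extend over resolutions of quotient singularities \cite[\S 1]{Steenbrink}. Thus a holomorphic form on $\X$ is of the first kind on $X$, and a holomorphic form on a stratum $B$ pulls back to a form of the first kind on the variety (\ref{product}).

By Deligne's theory, in its orbifold form \cite[\S 1]{Steenbrink}, global logarithmic forms are closed and
\[F^kH^k(X)=H^0\big(\X,\Omega^k(\log D)\big).\]
As a space of forms on $X$, this does not depend on the choice of normal crossing compactification. Its intersection with $W_k$ is the space of forms of the first kind.

\begin{lemma}
\label{residue}
Suppose that a logarithmic $k$-form $\omega$ on $X$ is not of the first kind. Then there are a stratum $B$ with $e\geq 1$ edges and a nonzero holomorphic $(k-e)$-form $\alpha$ on $B$ such that
\[(\psi_i'+\psi_i'')\cup[\alpha]=0\in H^*(B^{\circ})\]
for $i=1,\ldots,e$.
\end{lemma}

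\begin{proof}
Let $e$ be the least integer such that, everywhere locally on $\X$, the form $\omega$ is a sum of terms each containing at most $e$ factors $ds_i/s_i$. By assumption, $e\geq 1$. The Poincar\'e residues of $\omega$ along the strata with $e$ edges are holomorphic. By the minimality of $e$, one of them is nonzero; call it $\alpha$, and call its stratum $B$.

Let $\pi\colon T\to B^{\circ}$ be the fiber product of the circle bundles of $N_1,\ldots,N_e$. A tubular neighborhood gives a map $T\to X$, and by Leray's residue formula, the integral of $[\omega]$ over the fibers of $\pi$ is $\pm(2\pi\sqrt{-1})^e[\alpha]$. Each $\pi^*N_i$ is trivial, so every $x\in H^*(X)$ satisfies
\begin{equation}
\label{killed}
c_1(N_i)\cup\pi_*x=\pi_*\big(\pi^*c_1(N_i)\cup x\big)=0.
\end{equation}
Take $x=[\omega]$ and apply (\ref{normal}).
\end{proof}

\subsection{The Hodge bundle}
\label{hodge}

The next facts will be applied to a single vertex of $G$, so we write $h\geq 2$ for the genus and $m\geq 0$ for the number of marked points. Let $\E$ be the Hodge bundle on $\M_{h,m}$, with Chern classes $\lambda_j$. Mumford's relation \cite{Mumford} states that
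\begin{equation}
\label{mumford}
c(\E)\,c(\E^{\vee})=1.
\end{equation}
Following Faber \cite{Faber} and Buryak--Shadrin--Zvonkine \cite{BSZ}, we consider the class
\[\tau=\lambda_h\lambda_{h-1}\,\psi_2\cdots\psi_m,\]
in which no psi classes appear if $m\leq 1$.

\begin{lemma}
\label{support}
Let $W$ be a smooth projective variety with a surjective map to $\M_{h,m}$, and let $W^{\circ}$ be the preimage of $\cM_{h,m}$. If $z\in H^*(W)$ restricts to zero on $W^{\circ}$, then $\tau\cup z=0$.
\end{lemma}

\begin{proof}
By \cite[III, 8.2.8]{Deligne}, the class $z$ is a sum of pushforwards from resolutions of the components of $W\setminus W^{\circ}$. It therefore suffices to check that $\tau$ pulls back to zero under each gluing map.

At a nonseparating node, $\E$ has a trivial quotient line bundle, so $\lambda_h=0$. At a node separating components of genera $a,b>0$, we have $\E=\E_a\oplus\E_b$. Each term of $\lambda_h\lambda_{h-1}$ then contains $c_a(\E_a)^2$ or $c_b(\E_b)^2$, and these vanish by (\ref{mumford}). Finally, a rational tail carrying $j\geq 2$ marked points has $j-2$ moduli, while $\tau$ contains at least $j-1$ of its psi classes.
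\end{proof}

We also need the following standard positivity properties.

\begin{enumerate}
\item The bundle $\E$ is nef \cite{Fujita}, each $\psi_i$ is nef and big \cite{Keel}, and $\kappa_1$ is ample \cite{Cornalba}.
\item Over $\cM_{h,m}$, give $\E$ the Hodge metric $\|v\|^2=\int_C|v|^2$. For a nonzero $v\in H^0(C,K_C)$, let $\Theta_v$ be the real $(1,1)$-form given by the curvature of $\E$ in the direction $v$. By Griffiths' formula \cite{Griffiths}, its value on a tangent vector with Kodaira--Spencer class $\mu\in H^1(C,T_C)$ is a positive constant times $\|\mu\cup v\|^2/\|v\|^2$. Thus $\Theta_v$ is semipositive of rank $h$, and its kernel is the annihilator of
\[v\cdot H^0(K_C)\subset H^0(K_C^{2}).\]
\end{enumerate}
Here and below, $H^0(K_C^2)$ is regarded as a subspace of the cotangent space of $\cM_{h,m}$.

\section{Proof of Theorem \ref{main}}
\label{proof}

We first show that $\lambda_h\lambda_{h-1}$ detects every holomorphic form of degree at most $h-2$. We then apply this to the residues produced by Lemma \ref{residue}.

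\subsection{Schiffer variations}

Let $C$ be a smooth $m$-pointed curve of genus $h\geq 2$, assumed nonhyperelliptic if $h\geq 3$. Let $V$ be the tangent space to $\cM_{h,m}$ at $C$. For $v,w\in H^0(K_C)$, let $V_{v,w}\subset V$ be the annihilator of $v\cdot H^0(K_C)+w\cdot H^0(K_C)$.

\begin{lemma}
\label{schiffer}
Let $\alpha\in\bigwedge^pV^{\vee}$ be nonzero, where $p\leq h-2$. Then there exist $v$ and $w$ such that $V_{v,w}$ has codimension $2h-1$ and the restriction of $\alpha$ to $V_{v,w}$ is nonzero.
\end{lemma}

\begin{proof}
For $x\in C$, evaluation of quadratic differentials at $x$ in a local coordinate defines a vector $\sigma_x\in H^0(K_C^2)^{\vee}=H^1(T_C)$, the Schiffer variation at $x$. These vectors span $H^1(T_C)$.

Let $Z=x_1+\cdots+x_{h-2}$ be a general effective divisor, so that $h^0(Z)=1$ and $h^0(K_C-Z)=2$. The pencil $|K_C-Z|$ has no base points. This is clear for $h=2$. For $h\geq 3$, it follows from the general position theorem \cite[III.1]{ACGH}: a general canonical divisor is reduced, and any $h-1$ of its points impose independent conditions on $H^0(K_C)$.

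Let $v,w$ be a basis of $H^0(K_C-Z)$. By the base-point-free pencil trick, the kernel of
\[H^0(K_C-Z)\otimes H^0(K_C)\longrightarrow H^0(2K_C-Z)\]
is isomorphic to $H^0(Z)$. The image thus has dimension $2h-1$, which is the dimension of the target. It follows that $V_{v,w}$ has codimension $2h-1$, and that it is the preimage of the span of $\sigma_{x_1},\ldots,\sigma_{x_{h-2}}$ under the surjection $V\to H^1(T_C)$.

Now $V$ has a basis consisting of vectors in the kernel of this surjection together with lifts of Schiffer variations. The form $\alpha$ is nonzero on some $p$ vectors of that basis. These involve at most $p\leq h-2$ points of $C$, which we complete to a divisor $Z$ of degree $h-2$. The nonvanishing persists when the points and the lifts are moved slightly, so we may take $Z$ to be general.
\end{proof}

\subsection{Positivity of $\lambda_h\lambda_{h-1}$}

\begin{proposition}
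\label{positive}
Let $W$ be a connected smooth projective variety with a generically finite surjection onto $\M_{h,m}$, where $h\geq 2$. Let $\alpha$ be a nonzero holomorphic $p$-form on $W$ with $p\leq h-2$, and put $r=h-2+m-p$. If $\eta_1,\ldots,\eta_r$ are nef and big rational divisor classes on $W$, then
\[(\sqrt{-1})^{p^2}\int_W\alpha\wedge\overline{\alpha}\cdot\lambda_h\lambda_{h-1}\cdot\eta_1\cdots\eta_r>0.\]
\end{proposition}

\begin{proof}
Write $|\alpha|^2=(\sqrt{-1})^{p^2}\alpha\wedge\overline{\alpha}$. The product of this form with semipositive $(1,1)$-forms is nonnegative whenever it has top degree.

Let $\rho\colon P=\P(\E)\times_W\P(\E)\to W$, where $\P(\E)$ parameterizes one-dimensional quotients. Let $L_1,L_2$ be the two tautological quotient bundles, with first Chern classes $\xi_1,\xi_2$. These classes are nef. The pushforward of $\xi_1^{h-1+j}$ from $\P(\E)$ is the term of degree $j$ in $1/c(\E^{\vee})$, which is $\lambda_j$ by (\ref{mumford}). So the quantity in the statement equals
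\[I=\int_P|\alpha|^2\,\xi_1^{2h-1}\xi_2^{2h-2}\,\eta_1\cdots\eta_r.\]

\emph{Reduction to ample classes.} By Kodaira's lemma, $\eta_1$ is the sum of an ample class and an effective $\Q$-divisor. Each component of the latter contributes to $I$ the integral, over a resolution of its preimage in $P$, of $|\alpha|^2$ times a product of nef classes. Such an integral is nonnegative. We may therefore assume that $\eta_1$ is ample, and then, in turn, that all of the $\eta_j$ are ample. We represent them by K\"ahler forms on $W$.

\emph{Positivity at a point.} Over $P^{\circ}=\rho^{-1}(W^{\circ})$, the Hodge metric induces metrics on the $L_j$, with Chern forms $\xi_j^{\circ}$. A point of $P^{\circ}$ over a curve $C$ is given by the quotients of $H^0(K_C)$ by the orthogonal complements of two vectors $v$ and $w$. Split the tangent space at this point into vertical and horizontal parts using the Chern connection. Then
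\[\xi_1^{\circ}=\phi_1+\Theta_v,\qquad \xi_2^{\circ}=\phi_2+\Theta_w,\]
where $\phi_1,\phi_2$ are Fubini--Study forms on the two factors of the fiber. All four summands are semipositive. Hence the top form
\[\Phi=|\alpha|^2\,(\xi_1^{\circ})^{2h-1}(\xi_2^{\circ})^{2h-2}\,\eta_1\cdots\eta_r\]
is nonnegative on $P^{\circ}$ and satisfies
\[\Phi\geq\phi_1^{h-1}\phi_2^{h-1}\cdot\Theta_v^h\,\Theta_w^{h-1}\cdot|\alpha|^2\,\eta_1\cdots\eta_r.\]

Choose a general point of $W^{\circ}$. There $\alpha\neq 0$, the map to $\cM_{h,m}$ is \'etale, and $C$ is nonhyperelliptic if $h\geq 3$. Take $v$ and $w$ as in Lemma \ref{schiffer}. The kernel of $\Theta_v$ has codimension $h$. On this kernel, $\Theta_w$ has rank $h-1$, with null space $V_{v,w}$. It follows that
\[\Theta_v^h\,\Theta_w^{h-1}=\prod_{a=1}^{2h-1}\sqrt{-1}\,\theta_a\wedge\overline{\theta}_a\]
for some basis $\{\theta_a\}$ of the annihilator of $V_{v,w}$. The space $V_{v,w}$ has dimension $h-2+m=p+r$. On it, $|\alpha|^2\eta_1\cdots\eta_r$ is a positive volume form, since $\alpha$ is nonzero and the $\eta_j$ are positive definite. Thus $\Phi>0$ at this point of $P^{\circ}$. Fix a compact neighborhood $K\subset P^{\circ}$ of the point, so that $\int_K\Phi>0$.

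\emph{Comparison with the intersection number.} The Hodge metric is singular along the boundary, so we approximate it. Fix a K\"ahler form $A$ on $P$, and let $\epsilon>0$. We claim that $\xi_j+\epsilon[A]$ is represented by a smooth semipositive form $\xi_{j,\epsilon}$ with $\xi_{j,\epsilon}\geq\xi_j^{\circ}$ on $K$.

Choose a smooth metric on $\E$ over all of $W$. The Hodge metric is bounded below by a positive multiple of it. Indeed, a nonzero section of the dualizing sheaf of a stable curve is nonzero on some disc away from the nodes; one integrates over nearby discs and uses the compactness of the unit sphere bundle. The same bound then holds for the quotient metrics on $L_j$. Therefore
\[\xi_j^{\circ}=\theta+dd^c\varphi,\]
where $\theta$ is a smooth representative of $\xi_j$, and $\varphi$ is smooth on $P^{\circ}$ and bounded above.

Let $s$ be a section of a Hermitian line bundle on $P$ whose zero set is $P\setminus P^{\circ}$. For small $\delta>0$, the function $\varphi_1=\varphi+\delta\log|s|^2$ satisfies
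\[\theta+\epsilon A+dd^c\varphi_1\geq\xi_j^{\circ}\geq 0\]
on $P^{\circ}$, and it tends to $-\infty$ at the boundary. Since $\xi_j$ is nef, there is also a smooth function $\varphi_2$ on $P$ with $\theta+\epsilon A+dd^c\varphi_2>0$. Let $\varphi_3$ be the regularized maximum \cite[I.5.18]{Demailly} of $\varphi_1$ and $\varphi_2-c$, for a large constant $c$. It equals $\varphi_1$ near $K$ and $\varphi_2-c$ near the boundary. The form $\xi_{j,\epsilon}=\theta+\epsilon A+dd^c\varphi_3$ has the required properties.

We conclude that
\[I=\lim_{\epsilon\to 0}\int_P|\alpha|^2\,\xi_{1,\epsilon}^{2h-1}\xi_{2,\epsilon}^{2h-2}\,\eta_1\cdots\eta_r\geq\int_K\Phi>0.\qedhere\]
\end{proof}

Since $\tau$ vanishes on the boundary, the proposition gives a statement about the open moduli space.

\begin{corollary}
\label{lefschetz}
Let $Y$ be a connected variety that is finite and \'etale over $\cM_{h,m}$, and let $\alpha$ be a nonzero $p$-form of the first kind on $Y$, where $p\leq h-2$. Put $q=h-2-p$ if $m=0$, and $q=h-1-p$ if $m\geq 1$. Then, for every nef and big rational divisor class $\eta$ on $\M_{h,m}$,
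\[\eta^q\cup[\alpha]\neq 0\in H^*(Y).\]
In particular, if $m\geq 1$, then $[\alpha]$ is not annihilated by any nonempty sum of psi classes.
\end{corollary}

\begin{proof}
The stack $\M_{h,m}$ has a finite cover by a projective variety; for example, pull back the cover of $\M_h$ constructed in \cite{Looijenga}. Normalize this variety in a component of its fiber product with $Y$, and resolve singularities. This yields a variety $W$ as in Proposition \ref{positive}, together with a dominant map $W^{\circ}\to Y$ over $\cM_{h,m}$. The pullback of $\alpha$ is a nonzero holomorphic form on $W$.

If $\eta^q\cup[\alpha]$ vanished on $Y$, then Lemma \ref{support} would give
\[\int_W\alpha\wedge\overline{\alpha}\cdot\lambda_h\lambda_{h-1}\cdot\psi_2\cdots\psi_m\cdot\eta^q=0.\]
There are $h-2+m-p$ divisor classes following $\lambda_h\lambda_{h-1}$ in this expression, all nef and big. This contradicts Proposition \ref{positive}. For the last assertion, note that $q\geq 1$ when $m\geq 1$.
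\end{proof}

\subsection{Vanishing of residues}

It remains to find a vertex at which Corollary \ref{lefschetz} applies.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that some logarithmic $k$-form with $k\leq g-2$ has a pole. Let $B$ and $\alpha$ be given by Lemma \ref{residue}, and let $G$ be the type of $B$. Pull $\alpha$ back to a nonzero form of the first kind on $Y=\prod_uY_u$.

Choose a nonzero K\"unneth component of $\alpha$, of degree $p(u)$ on the factor $Y_u$. By (\ref{genus}),
\[\sum_up(u)=k-e<g-1-e=\sum_u\big(g(u)-1\big).\]
So there is a vertex $u$ with $0\leq p(u)\leq g(u)-2$. Write $Y=Y_u\times Y'$ and
\[\alpha=\sum_j\alpha_j\otimes\beta_j,\]
where the $\beta_j$ form a homogeneous basis of the forms of the first kind on $Y'$. The $\alpha_j$ are of the first kind on $Y_u$, and at least one of them is nonzero of degree $p(u)$. The classes $[\beta_j]$ are linearly independent in $H^*(Y')$.

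Since $G$ is connected and $e\geq 1$, some edge is incident to $u$. Denote its psi classes by $\psi'$ and $\psi''$, with $\psi'$ at $u$. If the edge is a loop, then Lemma \ref{residue} gives
\[(\psi'+\psi'')\cup[\alpha_j]=0\in H^*(Y_u)\]
for every $j$. This contradicts Corollary \ref{lefschetz}.

If the edge is not a loop, then Lemma \ref{residue} gives
\[\sum_j\big(\psi'\cup[\alpha_j]\big)\otimes[\beta_j]+\sum_j[\alpha_j]\otimes\big(\psi''\cup[\beta_j]\big)=0.\]
All of the first tensor factors lie in $\bigoplus_aW_aH^a(Y_u)$, which is a sum of pure Hodge structures. They have type $(*,1)$ in the first sum and type $(*,0)$ in the second. Hence the two sums vanish separately, and $\psi'\cup[\alpha_j]=0$ for every $j$. This again contradicts Corollary \ref{lefschetz}.

We have shown that $F^kH^k(X)$ consists of forms of the first kind, and so lies in $W_k$. The assertion about $\kappa_1$ follows from Corollary \ref{lefschetz} with $Y=X$ and $\eta=\kappa_1$.

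Finally, the Hodge types $(p,q)$ occurring in $H^k(X)$ satisfy $p,q\leq k\leq p+q$ \cite{Deligne}. We have excluded $p=k$ with $q>0$, and complex conjugation excludes $q=k$ with $p>0$. Every type of weight greater than $k$ therefore has $p,q\leq k-1$. This gives the bound $2k-2$, which for $k=2$ is purity.
\end{proof}

\begin{remark}
\label{limits}
The argument is confined to $F^k$ and its conjugate because $|\alpha|^2$ is pointwise nonnegative only for forms $\alpha$ of type $(p,0)$. The residues of other classes have mixed type, and Proposition \ref{positive} gives no information about them.
\end{remark}

\subsection{An alternative perspective}

In the top weight $2k$, the argument becomes elementary and has a direct meaning in the group $\Gamma$. Take $k$ disjoint, pairwise nonisotopic, essential and nonperipheral simple closed curves, with $1\leq k\leq g-2$. The $\ell$th powers of their Dehn twists generate a copy of $\mathbb{Z}^k$ in $\Gamma$, and hence define a class in $H_k(\Gamma;\Q)$. This class is zero.

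Indeed, it is represented by a fiber of the torus bundle $\pi\colon T\to B^{\circ}$ over a stratum with $k$ edges. Its pairing with $x\in H^k(X)$ is the constant $\pi_*x\in H^0(B^{\circ})$. By (\ref{genus}), some vertex has genus at least two. If the $i$th edge is incident to that vertex, then $c_1(N_i)\neq 0$ on $B^{\circ}$, by (\ref{normal}) and the case $\alpha=1$ of Corollary \ref{lefschetz}. Equation (\ref{killed}) now forces $\pi_*x=0$.

For $k=1$, this is the theorem of Bridson and Putman, and it uses only the nonvanishing of psi classes on the open moduli space in genus at least two. Below the top weight, the residues are holomorphic forms of positive degree on covers about which little is known. Lemma \ref{schiffer} is what allows them to be treated uniformly, since it depends only on the tangent space at a single point.

\end{document}
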